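\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\wV}{\widetilde{V}}
\newcommand{\wh}{\widetilde{\mathfrak{h}}}
\newcommand{\rs}{\mathrm{rs}}
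\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Coh}{Coh}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Irreducible stabilizer schemes]{Irreducible stabilizer schemes are normal and Cohen--Macaulay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a complex reductive group $G$ act on a smooth connected affine variety $X$. We prove that the scheme of pairs $(z,x)\in\fg\times X$ with $z\cdot x=0$ is reduced, normal and Cohen--Macaulay whenever it is irreducible. This happens exactly when no stabilizer has larger rank than a generic one. For the adjoint representation we recover the theorem of Sempliner--Yang on the commuting scheme. The new cases include commuting pairs of a Hamiltonian and a skew-Hamiltonian matrix, and the $26$-dimensional representation of $F_4$. For representations we also determine the coordinate ring, by a vector valued Chevalley restriction theorem.

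The Cohen--Macaulay property comes from a vanishing theorem for the Hodge cohomology of fixed loci in the Grothendieck--Springer resolution. For representations it gives flatness over $\fg/\!\!/G$, after which the remaining assertions are decided in semisimple rank at most one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Commuting pairs in a complex reductive Lie algebra form an irreducible variety \cite{Ric}. For decades it was unknown whether the scheme cut out by the commutator is reduced, normal, or Cohen--Macaulay. For matrices the problem goes back to Artin and Hochster. Ginzburg showed that the normalization is Cohen--Macaulay \cite{Gin}, and Li--Nadler--Yun showed that the ring of invariant functions is reduced \cite{LNY}. Recently Sempliner--Yang proved that the commuting scheme itself is normal and Cohen--Macaulay \cite{SY}.

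The commuting scheme is the total space of the family of centralizers. Any group action has a family of stabilizers, so the same question can be asked for any action. In this paper we determine all smooth affine varieties with a reductive group action for which the conclusion of Sempliner--Yang holds.

\subsection{The stabilizer scheme}
Let $G$ be a connected complex reductive group with Lie algebra $\fg$, acting on a smooth variety $X$. Write $z\cdot x\in T_xX$ for the infinitesimal action. The \emph{stabilizer scheme} is the zero scheme of this section of the tangent bundle,
\[\fI(X)=\fI_G(X):=\{(z,x)\in\fg\times X : z\cdot x=0\}.\]
It is the Lie algebra of the stabilizer group scheme
\[I(X)=I_G(X):=\{(g,x)\in G\times X : gx=x\},\]
whose quotient by $G$ is the inertia stack of $X/G$. The commuting scheme is $\fI(\fg)$.

Suppose $X$ is connected. Then $\fI(X)$ is connected, so it can only be normal if it is irreducible. This fails already for $\bC^\times$ scaling a line. We will show that there is no other obstruction.

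\subsection{Statement of results}\label{ss:results}
By the rank of a linear algebraic group we mean the dimension of a maximal torus.

\begin{theorem}\label{t:main1}
For a smooth connected affine $G$-variety $X$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item\label{m1a} $\fI(X)$ is irreducible.
\item\label{m1b} The function $x\mapsto\rk G_x$ attains its maximum on a dense subset of $X$.
\item\label{m1c} $\fI(X)$ is integral, normal and Cohen--Macaulay.
\end{enumerate}
\end{theorem}

The essential case is that of a representation $V$. There \ref{m1b} holds exactly when every nonzero weight of $V$ is a root and has multiplicity one. We then call $V$ a \emph{root module}. Root modules are built from trivial modules, adjoint modules, and the \emph{little adjoint} modules, whose highest weight is a dominant short root. A little adjoint module is an eigenspace of a pinned automorphism $\sigma$ of a simple Lie algebra $\fh$ with $\fh^\sigma=\fg$, as follows \cite[\S8.3]{Kac}.

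\begin{center}
\begin{tabular}{llll}
Type of $\fg$ & Little adjoint module & Type of $\fh$ & Order of $\sigma$\\ \hline
$B_n$ & $\bC^{2n+1}$ & $D_{n+1}$ & $2$\\
$C_n$ & $(\Lambda^2\bC^{2n})/\bC$ & $A_{2n-1}$ & $2$\\
$F_4$ & $\bC^{26}$ & $E_6$ & $2$\\
$G_2$ & $\bC^{7}$ & $D_4$ & $3$
\end{tabular}
\end{center}

For example, let $z$ be a generic skew-adjoint operator and $x$ a generic self-adjoint operator on a symplectic space of dimension $2n$. The theorem says that the entries of $zx-xz$ generate a prime ideal, and that the quotient ring is normal and Cohen--Macaulay.

For root modules we can describe the coordinate ring completely. Fix a maximal torus $T$ with Lie algebra $\ft$ and Weyl group $W$. For each root $\alpha$, let $e_\alpha\in\fg$ be a root vector and $s_\alpha\in W$ the reflection.

\begin{theorem}\label{t:main2}
Let $V$ be a root module, and put $d:=\dim G+\dim V^T$.
\begin{enumerate}[label=(\alph*)]
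\item\label{m2a} $\fI(V)$ is Cohen--Macaulay of pure dimension $d$, and so is every nonzero Koszul homology module of its defining equations. The map $\fI(V)\to\fg/\!\!/G$ is flat.
\item\label{m2b} $\fI(V)$ is integral and normal.
\item\label{m2c} Let $E$ be a finite dimensional representation of $G$. Restriction identifies the $G$-equivariant morphisms $\fI(V)\to E$ with the $W$-equivariant polynomial maps $F:\ft\times V^T\to E^T$ such that
\begin{itemize}
\item[$(\star)$] for every root $\alpha$ and every $k\geq1$, the map $e_\alpha^kF$ vanishes to order at least $k$ along the fixed space of $s_\alpha$ in $\ft\times V^T$.
\end{itemize}
In particular $\cO(\fI(V))^G\simeq\cO(\ft\times V^T)^W$.
\end{enumerate}
\end{theorem}

Our last result concerns the group scheme.

\begin{theorem}\label{t:main3}
Let $X$ satisfy the conditions of Theorem \ref{t:main1}. Assume either that $X$ is a representation, or that all closed orbits in $X$ have connected stabilizers. Then $I(X)$ is normal and Cohen--Macaulay.
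\end{theorem}

\subsubsection*{Earlier work}
For $V=\fg$, normality, the Cohen--Macaulay property and flatness over $\fg/\!\!/G$ are due to Sempliner--Yang \cite{SY}, who reach them through commuting pairs in the group. We claim no novelty for that case, although our proof includes it and does not use their theorem. For the little adjoint module of type $B_n$, the ideal of $\fI(V)$ is a Huneke--Ulrich almost complete intersection and is known to be perfect \cite{HU,Kus}. Type $G_2$ is a linear section of type $B_3$. For $V=0$, Theorem \ref{t:main2}\ref{m2c} is due to Khoroshkin--Nazarov--Vinberg \cite{KNV}.

Panyushev studied the varieties defined by brackets between eigenspaces of involutions in \cite{P13}. In \cite{P12} he suggested that nearly all results about the adjoint representation should have little adjoint analogues. (The commuting variety considered in \cite{P12} lies in $V\times V$, and is different from $\fI(V)$.) To our knowledge, reducedness, normality and the Cohen--Macaulay property of $\fI(V)$ were open for general $n$ in type $C_n$ and in type $F_4$, and Theorem \ref{t:main1} is new.

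\begin{remark}
In the little adjoint case, $\fI(V)$ is the fixed subscheme of a finite order automorphism of the commuting scheme of $\fh$. This does not reduce our theorems to \cite{SY}, since the properties in question do not pass to fixed subschemes. For an inner involution of $\fsl_2$, the same construction gives the scheme $za=zb=0$ in $\bA^3$, a plane meeting a line.
\end{remark}

\subsection{Structure of the argument: part \ref{Part1}}
Let $r:=\dim V^T$. The number of equations of $\fI(V)$ exceeds its codimension by $r$, so their Koszul complex is not a resolution when $r>0$. We remove the excess by passing to an analogue $\wV\to V$ of the Grothendieck--Springer map. The variety $\wV$ has a smooth invariant map to $V^T$, so $r$ of the equations of $\fI(\wV)$ can be discarded.

Let $N$ be the direct image of the Koszul complex of the remaining equations. It is self-dual. If it has no cohomology in positive degrees, duality forces it to be a Cohen--Macaulay module. An equivariant Gysin map then exhibits $\cO(\fI(V))$ as a direct summand of $N$.

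Thus the main point is to prove $H^q(\wV,\Omega^p)=0$ for $q>p$. Buchweitz--Hille observed that such vanishing follows from the existence of a tilting bundle \cite{BH}. We do not construct one on $\wV$. We show that the vanishing also holds on the fixed locus of a finite order automorphism that is compatible with a tilting bundle. This applies to the bundle of Bezrukavnikov--Mirkovi\'c \cite{BM} on the Grothendieck--Springer resolution of $\fh$.

For $V=\fg$, the concentration of $N$ in degree zero is due to Ginzburg \cite{Gin}. Propp \cite{Pro} used the bundle of \cite{BM} to prove the corresponding statement for coherent Springer sheaves. Related splittings of those sheaves appear in \cite{BCHN,Pro}.

\subsection{Structure of the argument: part \ref{Part2}}
Once $\fI(V)$ is Cohen--Macaulay and flat over $\fg/\!\!/G$, we may discard the intersections of root hyperplanes. What remains is \'etale locally induced from Levi subgroups of semisimple rank at most one, where the scheme is explicit. This gives normality, and Hartogs' lemma reduces Theorem \ref{t:main2}\ref{m2c} to a calculation for $\fsl_2$. The technique goes back to Soergel \cite{Soe}. We use it in the form found in Dhillon--Taylor \cite{DT}, where equivariant sections are recognized by their orders of vanishing along one wall at a time. Finally, Luna's slice theorem takes us from representations to smooth affine varieties.

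\subsection{Organization of the paper}
Conventions are fixed in Section \ref{s:notation}. Part \ref{Part1} proves the Cohen--Macaulay property for root modules.
\begin{itemize}
\item[-] Section \ref{s:koszul} gives a general criterion.
\item[-] Section \ref{s:root} constructs $\wV$ and bounds the dimension of $\fI(V)$.
\item[-] Section \ref{s:hodge} proves the vanishing theorem and Theorem \ref{t:main2}\ref{m2a}.
\end{itemize}
Part \ref{Part2} deduces the other results.
\begin{itemize}
\item[-] Section \ref{s:local} proves normality.
\item[-] Section \ref{s:order} describes the coordinate ring.
\item[-] Section \ref{s:general} proves Theorems \ref{t:main1} and \ref{t:main3}.
\end{itemize}

\section{Notation}\label{s:notation}

\subsection{Reductive groups}
We work over $\bC$. Fix a Borel subgroup $B\supset T$, whose roots are the positive roots, and put $\ell:=\dim T$. Let $\chi:\fg\to\fc:=\fg/\!\!/G\simeq\ft/W$ be the quotient map. The target is an affine space of dimension $\ell$, and each fiber consists of finitely many orbits. We also write $\chi$ for the composite $\fI(X)\to\fg\to\fc$. The superscript $\rs$ denotes the locus where $z$ is regular semisimple.

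\subsection{Coherent sheaves}
Complexes are graded cohomologically. Grothendieck duality $\bD$ is normalized so that a smooth $n$-dimensional variety has dualizing complex $\omega[n]$. If a coherent sheaf $M$ has support of dimension at most $d$, then $\bD M$ lies in degrees $\geq-d$. It lies in the single degree $-d$ exactly when $M$ is zero or Cohen--Macaulay of pure dimension $d$.

A \emph{tilting bundle} on a variety is a vector bundle $\cE$ that generates the derived category of quasi-coherent sheaves and has $\Ext^{>0}(\cE,\cE)=0$. Then $\RHom(\cE,-)$ is an equivalence with the derived category of right $\End(\cE)$-modules.

\part{The Cohen--Macaulay property}\label{Part1}

This part proves Theorem \ref{t:main2}\ref{m2a}. We isolate two conditions on a proper cover that make a stabilizer scheme Cohen--Macaulay, and then verify them for root modules.

\section{Koszul complexes}\label{s:koszul}
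In this section we compare the Koszul complexes of stabilizer schemes along a proper equivariant map.

\subsection{The complex of an action}
Let $Y$ be a smooth connected $G$-variety. Let $K_Y$ be the complex on $\fg\times Y$ with $\cO_\fg\boxtimes\Omega^p_Y$ in degree $-p$, whose differential is contraction with the vector field $z\cdot y$. This is the Koszul complex of the equations of $\fI(Y)$. So it is exact away from $\fI(Y)$, and its zeroth cohomology sheaf is $\cO_{\fI(Y)}$.

Wedge product makes $K_Y$ a sheaf of DG-algebras. It has a second grading, the \emph{weight}, in which one-forms on $Y$ and linear functions on $\fg$ have weight one. The differential preserves weight.

Write $\omega_Y$ also for $\cO_\fg\boxtimes\omega_Y$. Projection onto the lowest term is a map of complexes $\tau_Y:K_Y\to\omega_Y[\dim Y]$. The pairing $(a,b)\mapsto\tau_Y(ab)$ is perfect, giving
\begin{equation}\label{e:selfdual}
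K_Y\simeq\sHom(K_Y,\omega_Y[\dim Y]).
\end{equation}
If $f:Y\to X$ is equivariant, we write $f$ also for $\id_\fg\times f$. Pullback of forms commutes with the contractions, so it defines $f^*:K_X\to Rf_*K_Y$.

\subsection{A criterion}
Let $X$ be a smooth connected affine $G$-variety. By a \emph{cover} of $X$ we mean a projective equivariant surjection $f:Y\to X$, with $Y$ smooth and connected, that admits an equivariant $f$-ample line bundle.

\begin{proposition}\label{p:criterion}
Let $f:Y\to X$ be a cover, and let $Y\to\bA^r$ be a smooth $G$-invariant morphism. Put $d:=\dim G+r$, and assume that
\begin{enumerate}[label=(\roman*)]
\item\label{c1} $\dim\fI(X)\leq d$,
\item\label{c2} $H^q(Y,\Omega^p_Y)=0$ for $q>p$.
\end{enumerate}
Then every nonzero cohomology sheaf of $K_X$ is Cohen--Macaulay of pure dimension $d$. In particular this holds for $\cO_{\fI(X)}$.
\end{proposition}

\begin{proof}
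Let $y_1,\dots,y_r\in\cO(Y)$ be the coordinates of the map to $\bA^r$. They are invariant, so the differential of $K_Y$ kills each $dy_i$. Hence the powers of the ideal generated by the $dy_i$ form a finite decreasing filtration of $K_Y$ by subcomplexes. Its graded pieces are
\begin{equation}\label{e:graded}
\Lambda^j\bC^r\otimes K'[j],
\end{equation}
where $K'$ is the complex with $\cO_\fg\boxtimes\Omega^p_{Y/\bA^r}$ in degree $-p$. It is the Koszul complex of $z\cdot y$ regarded as a section of the relative tangent bundle. Put $N:=Rf_*K'$. This is a bounded complex with coherent cohomology, supported on $f(\fI(Y))\subset\fI(X)$.

First we show that $N$ lies in degrees $\leq0$. We claim that $H^q(Y,\Omega^p_{Y/\bA^r})=0$ for $q>p$. The kernel of $\Omega^p_Y\to\Omega^p_{Y/\bA^r}$ is an iterated extension of sheaves $\Omega^{p'}_{Y/\bA^r}$ with $p'<p$. By induction on $p$ it has no cohomology in degree $q+1$, so the claim follows from \ref{c2}. Since $\fg\times X$ is affine, the cohomology of $N$ is the abutment of a spectral sequence with terms $\cO(\fg)\otimes H^q(Y,\Omega^p_{Y/\bA^r})$ in total degree $q-p$. These vanish in positive total degree.

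Next we show that $N$ is a Cohen--Macaulay sheaf. As in \eqref{e:selfdual}, we have
\[K'\simeq\sHom(K',\omega_{Y/\bA^r}[\dim Y-r]).\]
The dualizing complex of $\fg\times Y$ is $\omega_{Y/\bA^r}[\dim Y+\dim G]$, so $\bD K'\simeq K'[d]$. As $f$ is proper,
\begin{equation}\label{e:Ndual}
\bD N\simeq N[d].
\end{equation}
By \ref{c1}, the cohomology sheaves of $N$ have support of dimension at most $d$. They lie in degrees $\leq0$, so $\bD N$ lies in degrees $\geq-d$. By \eqref{e:Ndual}, $N$ lies in degrees $\geq0$. Thus $N$ is a sheaf, and $\bD N$ lies in the single degree $-d$.

Finally we return to $K_X$. The direct image of \eqref{e:graded} lies in degree $-j$. Differentials in the spectral sequence of the filtration raise both $j$ and the cohomological degree, so they vanish. Hence
\[H^{-j}(Rf_*K_Y)\simeq\Lambda^j\bC^r\otimes N.\]
By Lemma \ref{l:split} below, $H^{-j}(K_X)$ is a direct summand of this sheaf. So its dual also lies in the single degree $-d$.
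\end{proof}

\subsection{The splitting}
The last step relied on the following lemma. The equivariant Chern class in its proof is that of Carrell--Lieberman \cite{CL}.

\begin{lemma}\label{l:split}
For any cover $f:Y\to X$, the map $f^*:K_X\to Rf_*K_Y$ has a left inverse in the derived category of $\fg\times X$.
\end{lemma}

\begin{proof}
Let $\cL$ be an equivariant $f$-ample line bundle. Choose local generators $s_i$, with $s_j=g_{ij}s_i$. The Lie algebra acts on local sections of $\cL$, say by $zs_i=\mu_i(z)s_i$, where $\mu_i$ is a local section of $\fg^*\otimes\cO_Y$. By the Leibniz rule, $\mu_j-\mu_i$ is the contraction of $d\log g_{ij}$ with $z\cdot y$, up to an overall sign. So with a suitable sign, $(\pm\mu_i,d\log g_{ij})$ is a \v Cech cocycle. It defines a class
\[h\in H^0(\fg\times Y,K_Y)\]
of weight one, whose restriction to $z=0$ is $c_1(\cL)\in H^1(Y,\Omega^1_Y)$.

Put $m:=\dim Y-\dim X$. Using the trace map of $f$, define
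\[\lambda:Rf_*K_Y\xrightarrow{h^m}Rf_*K_Y\xrightarrow{\tau_Y}Rf_*\omega_Y[\dim Y]\xrightarrow{\Tr}\omega_X[\dim X].\]
Multiplication by $h^m$ raises weight by $m$ and the trace lowers it by $m$, so $\lambda$ preserves weight. By \eqref{e:selfdual}, every morphism $K_X\to\omega_X[\dim X]$ has the form $a\mapsto\tau_X(ca)$ for a unique $c\in\cO(\fI(X))$. Let $c$ correspond to $\lambda\circ f^*$. It has weight zero, which means that $c\in\cO(X)$.

We compute $c$ by derived restriction to $z=0$, where $K_X$ becomes $\bigoplus_p\Omega^p_X[p]$. On the summand $\omega_X[\dim X]$ we find that multiplication by $c$ is the map
\[\eta\mapsto\Tr\big(c_1(\cL)^m\wedge f^*\eta\big).\]
Over a dense open subset of $X$ the map $f$ is smooth. There this map is multiplication by the degree of $\cL$ on the fibers, up to a nonzero normalizing constant. The degree is positive because $\cL$ is $f$-ample and $f$ is surjective. Hence $c$ is a nonzero constant.

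Now multiply using $f^*$ and then apply $\lambda$, to get $Rf_*K_Y\otimes K_X\to\omega_X[\dim X]$. By \eqref{e:selfdual}, this is adjoint to a morphism $Rf_*K_Y\to K_X$. Since $f^*$ respects products, the composite of this morphism with $f^*$ is multiplication by $c$.
\end{proof}

\section{Root modules}\label{s:root}
We now attach a cover to each root module, and check condition \ref{c1} of Proposition \ref{p:criterion}.

\subsection{Classification}
The following facts are standard.

\begin{lemma}\label{l:root}
For a finite dimensional representation $V$ of $G$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item\label{ra} $V$ is a root module.
\item\label{rb} $G\cdot V^T$ is dense in $V$.
\item\label{rc} $V=V^G\oplus\bigoplus_iV_i$, with one summand for each simple factor $\fg_i$ of $\fg$, where $V_i$ is zero or is the adjoint or little adjoint module of $\fg_i$.
\end{enumerate}
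\end{lemma}

\begin{proof}
The map $G\times V^T\to V$ is dominant exactly when its differential is surjective at some point $(1,v)$. This says that the $T$-equivariant map $\fg/\ft\to V/V^T$, $z\mapsto z\cdot v$, is surjective. So \ref{rb} implies \ref{ra}. Conversely, $e_\alpha:V^T\to V_\alpha$ is surjective by the representation theory of $\fsl_2$. Under \ref{ra}, a general $v\in V^T$ therefore has $\bC e_\alpha v=V_\alpha$ for all roots $\alpha$, which gives \ref{rb}.

Under \ref{ra}, the highest weight of a nontrivial irreducible summand is a dominant root. So the summand is the adjoint or little adjoint module of a simple factor. Two such modules for the same factor share a nonzero weight, which gives \ref{rc}. Finally \ref{rc} implies \ref{ra}, because the nonzero weights of a little adjoint module are the short roots, each with multiplicity one.
\end{proof}

\subsection{The cover}\label{ss:cover}
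Let $V$ be a root module and $r:=\dim V^T$. Define
\[V^+:=V^T\oplus\bigoplus_{\alpha>0}V_\alpha,\qquad \wV:=G\times^BV^+\subset G/B\times V.\]
The projection $\wV\to V$ is projective, and it is surjective by Lemma \ref{l:root}\ref{rb}. The anticanonical bundle of $G/B$ pulls back to an equivariant relatively ample line bundle. So $\wV$ is a cover of $V$.

The group $B$ acts trivially on the quotient $V^+/\bigoplus_{\alpha>0}V_\alpha\simeq V^T$. This gives a smooth $G$-invariant morphism $\wV\to V^T\simeq\bA^r$.

\subsection{The dimension bound}

\begin{proposition}\label{p:dim}
The fibers of $\chi:\fI(V)\to\fc$ have dimension at most $\dim G+r-\ell$. Consequently $\dim\fI(V)\leq\dim G+r$.
\end{proposition}

\begin{proof}
Let $z=s+e$ be the Jordan decomposition of an element of $\fg$. Complete $e$ to an $\fsl_2$-triple in the centralizer of $s$, with semisimple member $h$ (take $h=0$ if $e=0$). After conjugation, $s$ and $h$ lie in $\ft$. The kernel $V^z$ of $z$ is the kernel of $e$ on $V^s$. Its dimension is the total multiplicity of the eigenvalues $0$ and $1$ of $h$ on $V^s$. Therefore
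\[\dim V^z-r=\#\{\text{roots }\alpha : V_\alpha\neq0,\ \alpha(s)=0,\ \alpha(h)\in\{0,1\}\}.\]
The same formula applies to the root module $\fg$, so $\dim V^z-r\leq\dim\fg^z-\ell$. Hence the part of $\fI(V)$ lying over the orbit of $z$ has dimension
\[\dim G-\dim\fg^z+\dim V^z\leq\dim G+r-\ell.\]
Each fiber of $\chi$ is a finite union of such parts.
\end{proof}

\section{Hodge cohomology}\label{s:hodge}
This section checks condition \ref{c2} of Proposition \ref{p:criterion}, by realizing $\wV$ as a component of a fixed locus.

\subsection{The tilting bundle}
Let $\fh$ be a simple Lie algebra with flag variety $\mathcal B$. Its Grothendieck--Springer resolution is
\[\wh:=\{(x,\fb')\in\fh\times\mathcal B : x\in\fb'\}.\]
The extended affine braid group acts weakly on $D^b\Coh(\wh)$ by \cite{BR}. The action is generated by line bundles from $\mathcal B$, and by the closures of the graphs of the simple reflections acting over the regular semisimple locus. We need the following part of \cite[Theorem 1.5.1]{BM}.

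\begin{theorem}[Bezrukavnikov--Mirkovi\'c]\label{t:BM}
There is a unique bounded t-structure on $D^b\Coh(\wh)$, called exotic, for which direct image to $\fh$ is t-exact and the braid generators attached to the nodes of the affine Dynkin diagram are right t-exact. There is a tilting bundle $\cE$ on $\wh$, equivariant for scaling $x$, such that $\RHom(\cE,-)$ is t-exact for the exotic t-structure.
\end{theorem}

Let $\sigma$ be a pinned automorphism of $\fh$ and $\zeta$ a root of unity. They define a finite order automorphism of $\wh$,
\begin{equation}\label{e:gamma}
\gamma(x,\fb'):=(\zeta^{-1}\sigma x,\sigma\fb').
\end{equation}

\begin{lemma}\label{l:invariant}
We have $\Ext^{>0}(\cE,\gamma^*\cE)=0$.
\end{lemma}

\begin{proof}
The automorphism $\sigma$ permutes the line bundles and the graphs above according to the corresponding symmetry of the Dynkin diagram. So conjugation by $\sigma^*$ twists the braid group action by this symmetry, which permutes the generators attached to the affine Dynkin diagram. Also $\sigma$ commutes with the projection to $\fh$. By uniqueness, $\sigma^*$ preserves the exotic t-structure.

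The bundle $\cE$ lies in the heart, since $\RHom(\cE,-)$ is t-exact and conservative and $\RHom(\cE,\cE)$ lies in degree zero. Hence $\sigma^*\cE$ lies in the heart. Equivariance for scaling gives $\gamma^*\cE\simeq\sigma^*\cE$, and t-exactness gives the lemma.
\end{proof}

\subsection{Vanishing above the diagonal}

\begin{proposition}\label{p:hodge}
If $V$ is a root module, then $H^q(\wV,\Omega^p_{\wV})=0$ for $q>p$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:root}\ref{rc}, $\wV$ is the product of the affine space $V^G$ and the varieties $\wV_i$ attached to the simple factors. By the K\"unneth formula, we may assume that $\fg$ is simple and that $V$ is zero, adjoint, or little adjoint.

In each case there are $\fh,\sigma,\zeta$ as above such that $\fg=\fh^\sigma$ and $V$ is the $\zeta$-eigenspace of $\sigma$. For $V=0$ take $(\fg,\id,-1)$, and for $V=\fg$ take $(\fg,\id,1)$. Otherwise use the table in Section \ref{ss:results}, with $\zeta$ of the same order as $\sigma$.

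Let $\fb_\fh$ be the Borel subalgebra of the pinning. It is the sum of the nonnegative eigenspaces of the half sum $\check\rho$ of the positive coroots of $\fh$. The element $\check\rho$ is fixed by $\sigma$ and has abelian centralizer, so it is regular semisimple in $\fg$. We may take $\ft$ to be its centralizer in $\fg$, and the positive roots of $\fg$ to be those that are positive on it. Then $\fb_\fh\cap\fg=\fb$ and $\fb_\fh\cap V=V^+$.

The $G$-orbit of $\fb_\fh$ in the smooth variety $\mathcal B^\sigma$ is $G/B$. It is closed, and it is open because its tangent space $\fg/\fb$ equals $(\fh/\fb_\fh)^\sigma$. The fixed locus of \eqref{e:gamma} consists of the pairs $(x,\fb')$ with $\fb'\in\mathcal B^\sigma$ and $x\in\fb'\cap V$. Therefore $\wV$ is a connected component of this fixed locus. The proposition follows from Lemma \ref{l:invariant} and Lemma \ref{l:fixed} below.
\end{proof}

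It remains to prove the statement about fixed loci. For $\gamma=\id$ it is due to \cite{BH}.

\begin{lemma}\label{l:fixed}
Let $\gamma$ be a finite order automorphism of a smooth quasi-projective variety $Y$, with fixed locus $F$. Suppose that $Y$ has a tilting bundle $\cE$ with $\Ext^{>0}(\cE,\gamma^*\cE)=0$. Then $H^q(F,\Omega^p_F)=0$ for $q>p$.
\end{lemma}

\begin{proof}
Let $\iota:=(\gamma,\id):Y\to Y\times Y$, and let $\Delta_Y$ be the diagonal. We compute $R\Gamma(Y,L\iota^*\cO_{\Delta_Y})$ in two ways.

Duals and external products of perfect generators are generators \cite{BV}, so $\cE\boxtimes\cE^\vee$ is a tilting bundle on $Y\times Y$. The complex
\[\RHom(\cE\boxtimes\cE^\vee,\cO_{\Delta_Y})\simeq R\Gamma(Y,\cE^\vee\otimes\cE)\]
is a module in degree zero. A free resolution of this module represents $\cO_{\Delta_Y}$ by a complex in degrees $\leq0$ whose terms are direct sums of copies of $\cE\boxtimes\cE^\vee$. Pulling back by $\iota$ gives a complex in degrees $\leq0$ whose terms are direct sums of copies of $\gamma^*\cE\otimes\cE^\vee$. These have no higher cohomology by hypothesis, and $Y$ has finite cohomological dimension. So $R\Gamma(Y,L\iota^*\cO_{\Delta_Y})$ lies in degrees $\leq0$.

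On the other hand, let $i:F\to Y$ be the inclusion. The twisted Hochschild--Kostant--Rosenberg theorem \cite{ACH} says that
\begin{equation}\label{e:HKR}
L\iota^*\cO_{\Delta_Y}\simeq\bigoplus_p i_*\Omega^p_F[p].
\end{equation}
We recall the reason. If $\delta:F\to F\times F$ is the diagonal map, then $\iota\circ i=(i\times i)\circ\delta$. So restriction gives a map $L\iota^*\cO_{\Delta_Y}\to i_*L\delta^*\cO_{\Delta_F}$ of complexes supported on $F$. Formally near a point of $F$, the variety $Y$ is the product of $F$ with a vector space on which $\gamma$ is linear and $\gamma-1$ is invertible. On that factor the graph of $\gamma$ meets the diagonal transversally at the origin, so the map is an isomorphism. Now \eqref{e:HKR} is the usual theorem for $F$ \cite{Yek}.

By \eqref{e:HKR}, $H^q(F,\Omega^p_F)$ is a summand of the cohomology of $R\Gamma(Y,L\iota^*\cO_{\Delta_Y})$ in degree $q-p$.
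\end{proof}

\subsection{Proof of Theorem \ref{t:main2}\ref{m2a}}
Apply Proposition \ref{p:criterion} to the cover and the smooth morphism of Section \ref{ss:cover}. Its hypotheses hold by Propositions \ref{p:dim} and \ref{p:hodge}. So $\fI(V)$ and its nonzero Koszul homology modules are Cohen--Macaulay of pure dimension $d$. The fibers of $\chi:\fI(V)\to\fc$ have dimension at most $d-\ell$, and $\fc$ is smooth of dimension $\ell$. Hence $\chi$ is flat by miracle flatness. \qed

\part{Normality and the coordinate ring}\label{Part2}

By flatness, a subset of codimension two in $\fc$ has preimage of codimension at least two in $\fI(V)$. This part uses that fact to reduce the rest of Theorem \ref{t:main2} to semisimple rank one. We then treat general varieties.

\section{Localization in the Cartan directions}\label{s:local}
Throughout this section and the next, $V$ is a root module. We describe $\fI(V)$ away from the intersections of walls and deduce that it is normal.

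\subsection{Levi subgroups}
Let $L\supset T$ be a Levi subgroup with Lie algebra $\fl$. Let $\fl^\circ\subset\fl$ be the open set where $\ad z$ is invertible on $\fg/\fl$. The map $G\times^L\fl^\circ\to\fg$ is \'etale. Let $V_L\subset V$ be the invariants of the connected center of $L$. This is the sum of $V^T$ and the $V_\alpha$ with $\alpha$ a root of $L$, so it is a root module for $L$. Write $\fI_L(V_L)^\circ$ for the part of $\fI_L(V_L)$ over $\fl^\circ$.

\begin{lemma}\label{l:chart}
The base change of $\fI_G(V)\to\fg$ to $G\times^L\fl^\circ$ is $G\times^L\fI_L(V_L)^\circ$.
\end{lemma}

\begin{proof}
The base change is induced from the subscheme $z\cdot v=0$ of $\fl^\circ\times V$. Write $V=V_L\oplus V'$ as an $L$-module. Every weight of $V'$ is a weight of $\fg/\fl$, so the determinant of $z$ on $V'$ is a unit on $\fl^\circ$. The equations therefore say that $v\in V_L$ and $z\cdot v=0$.
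\end{proof}

For $L=T$, the map $G\times^T\ft^\circ\to\fg^{\rs}$ is a $W$-torsor. We obtain
\begin{equation}\label{e:rs}
\fI(V)^{\rs}\simeq G\times^{N_G(T)}(\ft^\circ\times V^T).
\end{equation}

\subsection{Semisimple rank one}\label{ss:rankone}
Let $L=L_\alpha$ be the Levi subgroup with roots $\pm\alpha$. It acts on $\fl\oplus V_L$ through its adjoint quotient $\mathrm{PGL}(2)$. By Lemma \ref{l:root},
\begin{equation}\label{e:rankone}
\fl\oplus V_L=A\oplus(\fsl_2\otimes U),
\end{equation}
where $L$ acts trivially on $A$ and $U$. Here $\dim U=1$ if $V_\alpha=0$, and $\dim U=2$ otherwise.

If $\dim U=1$, the equations $z\cdot v=0$ are trivial. If $\dim U=2$, they are the $2\times2$ minors of a $3\times2$ matrix, because the bracket $\Lambda^2\fsl_2\to\fsl_2$ is an isomorphism. In both cases
\begin{equation}\label{e:cone}
\fI_L(V_L)=A\times C,\qquad \cO(C)=\bigoplus_{n\geq0}\Sym^n(\fsl_2^*)\otimes\Sym^n(U^*),
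\end{equation}
where $C\subset\fsl_2\otimes U$ is the cone of decomposable tensors. It is either a vector space or the cone over $\mathbf P^2\times\mathbf P^1$. In particular it is integral, and smooth in codimension one.

\subsection{Proof of Theorem \ref{t:main2}\ref{m2b}}\label{ss:normal}
By flatness of $\chi$, the discriminant of $\fg$ is a nonzerodivisor in $\cO(\fI(V))$. So this ring embeds in $\cO(\fI(V)^{\rs})$, which is a domain by \eqref{e:rs}.

Let $\fc'\subset\fc$ be the image of the set of points of $\ft$ that lie on at most one root hyperplane. It is open, with complement of codimension at least two. By flatness, the same holds for $\chi^{-1}(\fc')\subset\fI(V)$. By the Jordan decomposition and Lemma \ref{l:chart}, $\chi^{-1}(\fc')$ is covered by the \'etale charts
\begin{equation}\label{e:charts}
G\times^L\fI_L(V_L)^\circ,\qquad L=T\ \text{ or }\ L=L_\alpha.
\end{equation}
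These are smooth in codimension one. Since $\fI(V)$ is Cohen--Macaulay, it is normal by Serre's criterion. \qed

\section{Orders of vanishing}\label{s:order}
We next determine which maps on $\ft\times V^T$ extend equivariantly to $\fI(V)$.

\subsection{Proof of Theorem \ref{t:main2}\ref{m2c}}
A $G$-equivariant morphism $\fI(V)\to E$ restricts to a $W$-equivariant map $F:\ft\times V^T\to E^T$. By \eqref{e:rs} and integrality, it is determined by $F$. It also restricts to an $L_\alpha$-equivariant morphism on the closed subscheme $\fI_{L_\alpha}(V_{L_\alpha})$. So $F$ satisfies $(\star)$, by Lemma \ref{l:rankone} below.

Conversely, let $F$ be $W$-equivariant and satisfy $(\star)$. By \eqref{e:rs}, it extends to an equivariant morphism $\widetilde F:\fI(V)^{\rs}\to E$. By Lemma \ref{l:rankone}, it also extends equivariantly to each $\fI_{L_\alpha}(V_{L_\alpha})$, and so defines a $G$-equivariant morphism on each chart \eqref{e:charts}. The regular semisimple part of the chart is dense and is swept out by $\ft^\circ\times V^T$. On it, this morphism therefore agrees with the pullback of $\widetilde F$. Thus $\widetilde F$ is regular on $\chi^{-1}(\fc')$. The complement has codimension at least two in the normal variety $\fI(V)$, so $\widetilde F$ is regular everywhere by Hartogs' lemma. \qed

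\subsection{The calculation in rank one}

\begin{lemma}\label{l:rankone}
Let $L=L_\alpha$. An $s_\alpha$-equivariant polynomial map $F:\ft\times V^T\to E^T$ extends to an $L$-equivariant morphism $\fI_L(V_L)\to E$ if and only if it satisfies $(\star)$ for the root $\alpha$.
\end{lemma}

\begin{proof}
The center of $L$ acts trivially on $\fI_L(V_L)$ and on $E^T$. So we may replace $E$ by its invariants under the center, and then by the irreducible representation $E_j$ of $\mathrm{PGL}(2)$ of dimension $2j+1$. Now $E^T$ is a line on which $s_\alpha$ acts by $(-1)^j$, and $e_\alpha^kE^T\neq0$ exactly when $k\leq j$.

In terms of \eqref{e:rankone}, we have $\ft\times V^T=A\times(\check\alpha\otimes U)$. The reflection fixes $A$ and acts by $-1$ on $U$. So the $s_\alpha$-equivariant maps satisfying $(\star)$ are the elements of
\begin{equation}\label{e:image}
\bigoplus_{n=j,\,j+2,\,j+4,\,\dots}\cO(A)\otimes\Sym^n(U^*)\otimes E^T.
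\end{equation}

On the other hand, $\Sym^n(\fsl_2^*)\simeq E_n\oplus E_{n-2}\oplus\cdots$. Hence a nonzero homogeneous equivariant map $\fsl_2\to E_j$ of degree $n$ exists exactly for the values of $n$ in \eqref{e:image}, and it is unique up to a scalar. It does not vanish at $\check\alpha$, since the conjugates of multiples of $\check\alpha$ are dense. By \eqref{e:cone}, the restrictions of equivariant morphisms $A\times C\to E_j$ therefore form exactly the space \eqref{e:image}.
\end{proof}

\section{Smooth affine varieties}\label{s:general}
We finish by reducing Theorems \ref{t:main1} and \ref{t:main3} to Theorem \ref{t:main2}.

\subsection{Slices}\label{ss:slices}
Let $X$ be a smooth connected affine $G$-variety, and let $x\in X$ have closed orbit. Then $H:=G_x$ is reductive, and it acts on the slice representation $V_x:=T_xX/(\fg\cdot x)$. Luna's theorem \cite{Lun} provides a smooth affine $H$-stable locally closed subvariety $S\ni x$ and equivariant maps
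\begin{equation}\label{e:luna}
X\longleftarrow G\times^HS\longrightarrow G\times^HV_x,
\end{equation}
each of which is the base change of an \'etale map of invariant theory quotients. As $x$ varies, the images of the left hand maps cover $X$.

Both maps in \eqref{e:luna} preserve stabilizers, and the formation of $\fI$ and of $I$ commutes with base change along them. Moreover
\[\fI_G(G\times^HV_x)\simeq G\times^H\fI_H(V_x),\qquad I_G(G\times^HV_x)\simeq G\times^HI_H(V_x).\]
Normality and the Cohen--Macaulay property are local in the smooth topology. So they hold for $\fI_G(X)$ if they hold for every $\fI_H(V_x)$, and likewise for $I$. Note that $\fI_H(V_x)$ depends only on the identity component $H^\circ$.

\subsection{Proof of Theorem \ref{t:main1}}
Embedding $X$ in a representation shows that only finitely many subgroups of $T$ occur as $T$-stabilizers of points of $X$. Let $T_1,\dots,T_n$ be their identity components, with Lie algebras $\ft_i$, and put $X_i:=G\cdot X^{T_i}$. Any maximal torus of a stabilizer $G_x$ is conjugate to some $T_i$ with $x\in X_i$. So the largest rank of a stabilizer is $k:=\max_i\dim T_i$. It is attained exactly on the constructible set
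\[X_{\max}:=\bigcup_{\dim T_i=k}X_i.\]

Assume \ref{m1a}. If $z\in\fg_x$, then the semisimple part of $z$ lies in the Lie algebra of a maximal torus of $G_x$. Therefore the image of the map $\fI(X)\to\fc\times X$ is $\bigcup_i\chi(\ft_i)\times X_i$. Each $\chi(\ft_i)$ is closed of dimension $\dim T_i$. The closure of the image is irreducible, so it equals $\chi(\ft_j)\times\overline{X_j}$ for a single $j$. Projecting to $\fc$ shows that $\dim T_j=k$, and projecting to $X$ shows that $X_j$ is dense. This proves \ref{m1b}.

Assume \ref{m1b}. Then $X_{\max}$ contains a dense open subset of $X$. Let $x$ have closed orbit and stabilizer $H$. By \eqref{e:luna}, a general point of $V_x$ has stabilizer of rank $k$ in $H$. Since $\rk H\leq k$, such a point is fixed by a maximal torus of $H^\circ$. By Lemma \ref{l:root}, $V_x$ is a root module for $H^\circ$. Theorem \ref{t:main2} and Section \ref{ss:slices} show that $\fI(X)$ is normal and Cohen--Macaulay. It is connected, because scaling $z$ contracts it to $X$. Hence it is integral, which proves \ref{m1c}.

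Finally, \ref{m1c} implies \ref{m1a}. \qed

\subsection{Proof of Theorem \ref{t:main3}}
We have just seen that the slice representations of $X$ are root modules. So under either hypothesis, it suffices to treat a root module $V$ of a connected group $G$.

Let $(g,v)\in I(V)$, and let $g=su$ be the Jordan decomposition. Since $G$ is connected, we may assume $s\in T$. Let $L$ be the identity component of the centralizer of $s$. It is reductive and contains $T$ and $u$. Its roots are those with $\alpha(s)=1$, so the fixed space $V^s$ is a root module for $L$.

The map $G\times L\to G$ given by $(a,l)\mapsto asla^{-1}$ is smooth at $(1,u)$, because $\Ad(su)-1$ is invertible on $\fg/\fl$. The pullback of $I_G(V)$ along it is isomorphic to
\[G\times\{(l,w)\in L\times V : slw=w\}.\]
For $l$ near $u$, the operator $sl-1$ is invertible on the sum of the nontrivial eigenspaces of $s$. So near $(u,v)$ the second factor equals $I_L(V^s)$.

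The exponential $\fl\to L$ is a local analytic isomorphism at the nilpotent element $\log u$. As operators on $V^s$,
\[\exp(z)-1=\Big(\sum_{n\geq0}\frac{z^n}{(n+1)!}\Big)z,\]
and the first factor is invertible for $z$ near $\log u$. Hence the completed local ring of $I_L(V^s)$ at $(u,v)$ is that of $\fI_L(V^s)$ at $(\log u,v)$. It is normal and Cohen--Macaulay by Theorem \ref{t:main2}. Both properties descend to $I_G(V)$ at $(g,v)$. \qed

\begin{remark}
Some connectedness hypothesis is needed in Theorem \ref{t:main3}. The variety $\mathrm{GL}(3)\times^{\mathrm O(3)}\bC^3$ satisfies Theorem \ref{t:main1}\ref{m1b}. But the part of $I_{\mathrm O(3)}(\bC^3)$ with determinant $-1$ has two irreducible components, and they meet. One is the locus $v=0$, of dimension $3$. The other consists of a reflection and a vector in its mirror, and has dimension $4$.
\end{remark}

\begin{thebibliography}{BCHN}

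\bibitem[ACH]{ACH} D.~Arinkin, A.~C\u{a}ld\u{a}raru, M.~Hablicsek, \emph{Formality of derived intersections and the orbifold HKR isomorphism}, J. Algebra \textbf{540} (2019).

\bibitem[BCHN]{BCHN} D.~Ben-Zvi, H.~Chen, D.~Helm, D.~Nadler, \emph{Coherent Springer theory and the categorical Deligne--Langlands correspondence}, Invent. Math. \textbf{235} (2024).

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. \textbf{178} (2013).

\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012).

\bibitem[BV]{BV} A.~Bondal, M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003).

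\bibitem[BH]{BH} R.-O.~Buchweitz, L.~Hille, \emph{Hochschild (co-)homology of schemes with tilting object}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem[CL]{CL} J.~Carrell, D.~Lieberman, \emph{Vector fields and Chern numbers}, Math. Ann. \textbf{225} (1977).

\bibitem[DT]{DT} G.~Dhillon, J.~Taylor, \emph{The universal monodromic Arkhipov--Bezrukavnikov equivalence}, arXiv preprint (2025).

\bibitem[Gin]{Gin} V.~Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. \textbf{161} (2012).

\bibitem[HU]{HU} C.~Huneke, B.~Ulrich, \emph{Divisor class groups and deformations}, Amer. J. Math. \textbf{107} (1985).

\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[KNV]{KNV} S.~Khoroshkin, M.~Nazarov, E.~Vinberg, \emph{A generalized Harish-Chandra isomorphism}, Adv. Math. \textbf{226} (2011).

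\bibitem[Kus]{Kus} A.~Kustin, \emph{Huneke--Ulrich almost complete intersections of Cohen--Macaulay type two}, J. Algebra \textbf{174} (1995).

\bibitem[LNY]{LNY} P.~Li, D.~Nadler, Z.~Yun, \emph{Functions on the commuting stack via Langlands duality}, Ann. of Math. \textbf{200} (2024).

\bibitem[Lun]{Lun} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem[P12]{P12} D.~Panyushev, \emph{Invariant theory of little adjoint modules}, arXiv:1205.5200.

\bibitem[P13]{P13} D.~Panyushev, \emph{Commuting involutions of Lie algebras, commuting varieties, and simple Jordan algebras}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Pro]{Pro} O.~Propp, \emph{Cohomological boundedness of twisted coherent Springer sheaves}, arXiv:2602.17927.

\bibitem[Ric]{Ric} R.~Richardson, \emph{Commuting varieties of semisimple Lie algebras and algebraic groups}, Compositio Math. \textbf{38} (1979).

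\bibitem[SY]{SY} J.~Sempliner, X.~Yang, \emph{On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[Soe]{Soe} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Yek]{Yek} A.~Yekutieli, \emph{The continuous Hochschild cochain complex of a scheme}, Canad. J. Math. \textbf{54} (2002).

\end{thebibliography}

\end{document}
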